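\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float,epigraph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\C}{\mathcal{C}}
\floatstyle{ruled}
\newfloat{pricing}{thbp}{lop}
\floatname{pricing}{Pricing Scheme}

\title{Pricing Online Taxis: The Base of the Exponent is Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\epigraph{\itshape ``A man who knows the price of everything and the value of nothing.''}{Oscar Wilde, \emph{Lady Windermere's Fan}}

\begin{abstract}
We study the online $k$-taxi problem, in which $k$ taxis carry passengers through a metric space and only empty driving is charged. The deterministic competitive ratio on general metrics was known to lie between $2^k-1$ and $81^{k-1}$. We prove that it is at most $28k\,2^k$. The ratio is therefore $2^{k+O(\log k)}$, and the same holds for randomized algorithms against adaptive online adversaries.

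The algorithm posts prices computed from the past and serves each passenger greedily. It is a generalized work function algorithm and runs in polynomial time. We charge its decisions to imaginary markets with fixed surcharges, and show that each additional taxi essentially at most doubles the bound on the total charge. With another value of its one parameter, the algorithm is $(2n-3)$-competitive on every $n$-point metric. This is exactly optimal for $k\ge n-1$.
\end{abstract}

\section{Introduction}

We consider a dispatcher who must send taxis to passengers without knowing where later passengers will appear. The \emph{$k$-taxi problem}, proposed by Karloff and introduced by Fiat, Rabani and Ravid \cite{FRR} in 1990, models this as follows:
\begin{itemize}
\item There are $k$ taxis, at given points of a metric space with distance function $d$.
\item Passengers $t=1,2,\ldots,T$ arrive one by one. Passenger $t$ has a pick-up point $r_t$ and a drop-off point $s_t$.
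\item Before the next arrival, some taxi drives empty to $r_t$ and carries the passenger to $s_t$. The cost is the distance driven empty.
\end{itemize}
This is often called the \emph{hard} $k$-taxi problem. The case $r_t=s_t$ is the $k$-server problem.

Let $\ALG$ be the cost of an online algorithm and $\OPT$ the cost of the best schedule in hindsight. The algorithm is $\rho$-competitive if $\ALG\le\rho\cdot\OPT+\beta$ for every sequence of passengers, where $\beta$ does not depend on the sequence. Our upper bounds have $\beta=0$.

Sending the nearest taxi is not competitive. If passengers alternate between two nearby points, one taxi shuttles forever while a second, distant taxi stays idle. A discount on the idle taxi that grows with the wasted distance would end the shuttling.

Cohen, Eden, Fiat and Je\.z \cite{CEFJ} developed such corrections into a method, which they call \emph{dynamic posted pricing}. Prices are computed from the history, and each decision minimizes immediate cost plus price. In their treatment of task systems they also replace the true input by an \emph{imaginary} one that can be compared with it step by step. Their aim was to have selfish agents match the performance of known algorithms. Our argument has features resembling these two devices, and concerns a problem for which no algorithm close to the lower bound was known.

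Our argument involves three objects:
\begin{enumerate}
\item \emph{The pricing scheme.} A taxi is priced by how much taking it would change the cost of the best schedule consistent with the taxis taken so far. This is the only object that is computed.
\item \emph{Imaginary markets.} Each market places a fixed surcharge on taxis, according to their location, and serves the passengers optimally offline. What a passenger pays under the scheme is at most her marginal cost in one of these markets.
\item \emph{Imaginary fleets.} A fleet forgets all passengers up to some time and restarts from a prescribed set of taxis. We show that forgetting can lower a marginal cost only if the intervening passengers can be served cheaply with one taxi fewer. This yields an induction on the number of taxis.
\end{enumerate}

\subsection{Problems and Results}

\subsubsection*{The $k$-taxi problem on general metrics \cite{FRR,CK,CHP}}

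Coester and Koutsoupias \cite{CK} proved that no deterministic algorithm has a ratio below $2^k-1$ on all metrics. Their bound also holds for randomized algorithms against an adaptive online adversary. For general $k$, no upper bound depending on $k$ alone was known until Coester, Huang and Poon \cite{CHP} obtained $9^{k-1}$ with randomization and $81^{k-1}$ without it. The base of the exponent remained open in both models.

We show that the base is $2$ in both, by giving a deterministic algorithm with ratio at most $28k\,2^k$ (Corollary~\ref{cor:main}). This improves the deterministic bound for all $k\ge3$ and the randomized bound for all $k\ge5$. A factor of $O(k)$ remains between the upper and lower bounds.

\subsubsection*{The $k$-taxi problem on $n$ points \cite{BBCS,GKP}}

When taxis outnumber locations, one would like a bound in terms of the number of points $n$. The previous bounds of this kind that we know of are randomized and grow with $k$.

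We give a deterministic ratio of $2n-3$ for every $n\ge2$ and every $k$, and a matching lower bound for $k\ge n-1$ (Corollary~\ref{cor:n}). If only the initial and drop-off points are confined to $n$ locations, the ratio is at most $2n-1$.

\section{Related Work}

Coester and Koutsoupias \cite{CK} showed that the deterministic ratio for two taxis is $9$, and Coester and Poon \cite{CP} gave a constant ratio for three. On hierarchically separated trees, a ratio of $2^k-1$ was obtained with randomization in \cite{CK} and deterministically by Buchbinder, Coester and Naor \cite{BCN}. The algorithm of \cite{CHP} for general metrics is a variant of Harmonic that ranks the taxis. Its derandomization squares the ratio.

Against oblivious adversaries, the known ratios include $O(2^k\log n)$ \cite{CK}, $O((n\log k)^2\log n)$ \cite{BBCS}, and a bound polylogarithmic in $n$, $k$ and the aspect ratio \cite{GKP}.

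The $k$-taxi problem contains deterministic traversal of layered graphs of width $k$ \cite{CK}. For that problem, Fiat et al.\ \cite{FFKRRV} obtained $O(9^k)$ by recursion on the width, Burley \cite{Burley} obtained $O(k2^k)$ with a generalized work function algorithm, and Coester and Tudose \cite{CT} recently obtained $O(2^k)$. Our main result extends Burley's bound to the whole $k$-taxi problem. Induction on the number of servers goes back to \cite{FRR}.

The decision rule we analyze is a known one. It is the generalized work function rule in the form that Koutsoupias and Nanavati \cite{KN} studied for online matching, here with release times, and it is close to the Robust Matching algorithm of Raghvendra \cite{Rag}. Lemma~\ref{lem:charge} is a version, stated with prices, of the extended cost and duality arguments of Koutsoupias and Papadimitriou \cite{KPap}. Keeping one account per point, as in Section~\ref{sec:few}, is familiar from metrical task systems \cite{BLS}. Our main contribution is Theorem~\ref{thm:fleet}.

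Section~\ref{sec:few} also covers \emph{online transportation}, where requests are assigned to $n$ sites with fixed capacities. Kalyanasundaram and Pruhs \cite{KP98} conjectured a deterministic ratio of $2n-1$, matching the lower bound of \cite{KP93,KMV}. Upper bounds of $8n-5$, $8n-7$, about $6.66n$ and about $5.64n$ appear in \cite{HI,AMPU,SDR,Jeang}, respectively. Corollary~\ref{cor:transport} gives $2n-1$. The arXiv entry of \cite{AMPU} also appears under the title \emph{The Optimal Deterministic Competitive Ratio for Online Transportation}. We have read only the version that proves $8n-7$, and so we claim no priority for this corollary.

\section{Pricing Taxis}\label{sec:scheme}

\subsection{Problem Definition}

A schedule is \emph{lazy} if a taxi drives empty only when going directly to the passenger it is about to carry. By the triangle inequality, postponing all other moves never increases the cost, online or offline. We therefore consider only lazy schedules.

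We describe schedules as matchings. A \emph{slot} stands for a taxi waiting for its next ride. There are $k$ slots \emph{released} at time $0$, located at the initial points. For each $t\ge1$, one slot is released at time $t$, located at $s_t$. Different slots may share a location. When a slot appears as an argument of $d$, we mean its location.

We write $(a,b]$ for the set of passengers $\{a+1,\ldots,b\}$. A \emph{matching} of a set of passengers assigns distinct slots to all of them, so that passenger $t$ gets a slot released at time at most $t-1$. The \emph{length} of a matching $M$ is
\[
d(M)=\sum_{(t,x)\in M}d(r_t,x).
\]
Lazy schedules correspond to matchings of $(0,T]$: at any moment, the taxis are at the slots that have been released and not yet used. We call these slots \emph{free}. In particular, $\OPT$ is the minimum length of a matching of $(0,T]$.

\subsection{Matchings}

We use the standard exchange along an alternating path.

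\begin{lemma}\label{lem:switch}
Let $M$ be a matching of a set $R$ of passengers, and let $N$ be a matching of $R\cup\{t\}$, where $t\notin R$. There are a slot $x$ used by $N$ but not by $M$, a matching $M'$ of $R\cup\{t\}$, and a matching $N'$ of $R$, such that:
\begin{enumerate}
\item $M'$ uses the slots of $M$ together with $x$.
\item $N'$ uses the slots of $N$ except for $x$.
\item $M'$ and $N'$ together have the same multiset of edges as $M$ and $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the multigraph formed by $M$ and $N$, passenger $t$ has degree one, every passenger of $R$ has degree two, and every slot has degree at most two. The component of $t$ is thus a path. It starts with an edge of $N$, alternates between $N$ and $M$, and ends at a slot $x$ that has no edge of $M$. Exchange the edges of this path between the two matchings.
\end{proof}

\subsection{Pricing Scheme}

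Let $X_t$ be the set of slots that the algorithm has used for the first $t$ passengers. Let $\Phi_t$ be the minimum length of a matching of $(0,t]$ that uses exactly the slots in $X_t$. Thus $\Phi_0=0$ and $\Phi_T\ge\OPT$.

Before passenger $t$ arrives, we price each free slot $x$ for each possible pick-up point $v$. Imagine that $r_t=v$, and let $\Phi_t(x,v)$ be the minimum length of a matching of $(0,t]$ that uses exactly $X_{t-1}\cup\{x\}$. Such a matching exists, and $\Phi_t(x,v)$ depends only on the past.

\begin{pricing}[H]
\textbf{Input:} A parameter $\lambda\ge1$ and an online sequence of passengers. Initially $X_0=\emptyset$.

For each passenger $t$:
\begin{enumerate}
\item Before she arrives, post $P_t(x,v)=\lambda\bigl(\Phi_t(x,v)-\Phi_{t-1}\bigr)$ for every free slot $x$ and point $v$.
\item Serve her from a free slot $x_t$ that minimizes $d(r_t,x)+P_t(x,r_t)$, breaking ties arbitrarily.
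\item Set $X_t=X_{t-1}\cup\{x_t\}$.
\end{enumerate}
\caption{Prices for the $k$-taxi problem.}\label{scheme}
\end{pricing}

Prices may be negative. Only the $k$ prices with $v=r_t$ need to be evaluated, and each takes one minimum cost matching computation. Appendix~\ref{app} traces the scheme on a small input.

The prices paid telescope, since $P_t(x_t,r_t)=\lambda(\Phi_t-\Phi_{t-1})$. Therefore
\begin{equation}\label{eq:telescope}
\ALG+\lambda\cdot\OPT\le\sum_{t=1}^T\bigl(d(r_t,x_t)+P_t(x_t,r_t)\bigr).
\end{equation}

\subsection{Charging to ``Imaginary'' Markets}

A \emph{market} $c$ assigns a cost $c(t,x)\ge0$ to each passenger $t$ and slot $x$. Let $c(M)$ be the total cost of a matching $M$, and let $F_c(t)$ be the minimum cost of a matching of $(0,t]$. The \emph{marginal cost} of passenger $t$ is
\[
\Delta_c(t)=F_c(t)-F_c(t-1).
\]
It is nonnegative, because deleting an edge cannot increase the cost of a matching.

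For each point $v$ we define a market in which slot $x$ carries the fixed surcharge $d(x,v)$, and passenger $t$ receives the fixed rebate $d(r_t,v)$:
\[
c_v(t,x)=\lambda\, d(r_t,x)+d(x,v)-d(r_t,v).
\]
By the triangle inequality,
\begin{equation}\label{eq:range}
(\lambda-1)\,d(r_t,x)\le c_v(t,x)\le(\lambda+1)\,d(r_t,x).
\end{equation}
We write $F_v$ and $\Delta_v$ for $F_{c_v}$ and $\Delta_{c_v}$. These quantities do not depend on the decisions of the algorithm.

\begin{lemma}\label{lem:charge}
For every passenger $t$ and every point $v$,
\[
d(r_t,x_t)+P_t(x_t,r_t)\le\Delta_v(t)+2d(r_t,v).
\]
\end{lemma}
\begin{proof}
Let $M$ attain $\Phi_{t-1}$, let $N$ attain $F_v(t)$, and take $x,M',N'$ from Lemma~\ref{lem:switch}. The slot $x$ is used by $N$, so it was released before time $t$. It is not used by $M$, so it is free. Since $M'$ uses exactly $X_{t-1}\cup\{x\}$,
\[
P_t(x,r_t)\le\lambda\bigl(d(M')-d(M)\bigr)=\lambda\bigl(d(N)-d(N')\bigr).
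\]
The matchings $N$ and $N'$ involve the same passengers and slots, apart from $t$ and $x$. All other surcharges and rebates therefore cancel. As $F_v(t-1)\le c_v(N')$, we get
\begin{align*}
\Delta_v(t)&\ge c_v(N)-c_v(N')\\
&=\lambda\bigl(d(N)-d(N')\bigr)+d(x,v)-d(r_t,v)\\
&\ge P_t(x,r_t)+d(r_t,x)-2d(r_t,v).
\end{align*}
The lemma follows because $x_t$ minimizes distance plus price among the free slots.
\end{proof}

Together with \eqref{eq:telescope}, this gives:

\begin{corollary}\label{cor:charge}
For any points $v_1,\ldots,v_T$,
\[
\ALG+\lambda\cdot\OPT\le\sum_{t=1}^T\bigl(\Delta_{v_t}(t)+2d(r_t,v_t)\bigr).
\]
\end{corollary}

\section{Pricing Fleets on General Metrics}\label{sec:general}

We will apply Corollary~\ref{cor:charge} with $v_t=r_t$. Within one market, the marginal costs add up to at most $(\lambda+1)\OPT$. The difficulty is that every passenger may be charged to a different market. In this section we bound the sum of the \emph{largest} marginal costs over any family of markets whose costs are close to the true distances.

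\subsection{Notation}

Fix $\gamma\ge1$ and a finite nonempty family $\C$ of markets such that
\begin{equation}\label{eq:close}
d(r_t,x)\le c(t,x)\le\gamma\, d(r_t,x)\qquad\text{for all $c\in\C$ and all $t,x$.}
\end{equation}

A \emph{fleet} is a pair $S=(a,Z)$, where $0\le a\le T$ and $Z$ is a nonempty set of slots released at times at most $a$. Its \emph{size} is $|Z|$. The \emph{slots of $S$} are those in $Z$ and those released after time $a$. A matching is \emph{in $S$} if it uses only slots of $S$. Thus $S$ is an imaginary instance with $|Z|$ taxis that start at $Z$ and serve the passengers after $a$.

For $t\ge a$, let $F^S(t)$ be the minimum length of a matching of $(a,t]$ in $S$, and let $F_c^S(t)$ be the minimum cost of such a matching in market $c$. Both are finite, since one taxi can serve everyone. Both vanish at $t=a$ and are nondecreasing in $t$. By \eqref{eq:close},
\begin{equation}\label{eq:sandwich}
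F^S(t)\le F_c^S(t)\le\gamma F^S(t).
\end{equation}
For $t>a$, define
\[
\Delta_c^S(t)=F_c^S(t)-F_c^S(t-1),\qquad \nabla^S(t)=\max_{c\in\C}\Delta_c^S(t).
\]

A fleet $S'=(a,Z)$ is a \emph{subfleet} of $S=(a_0,Z_0)$ if $a\ge a_0$ and every slot in $Z$ is a slot of $S$. In that case every slot of $S'$ is a slot of $S$. The \emph{price} of $S'$ is the most that any market would lose by reserving $Z$:
\[
\pi^S(S')=\max_{c\in\C}\Bigl(\min_M c(M)-F_c^S(a)\Bigr),
\]
where $M$ ranges over the matchings of $(a_0,a]$ in $S$ that use no slot of $Z$. The price is nonnegative, and it is infinite if there is no such matching. Replacing $Z$ by a subset cannot increase it.

\subsection{Giving Up a Taxi}

Suppose that a passenger has a larger marginal cost in a fleet than in one of its subfleets. We show that the passengers between the start of the subfleet and her arrival can then be served with fewer taxis than the subfleet has. We need two ways of choosing where these taxis start.

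\begin{lemma}\label{lem:drop}
Let $S'=(a,Z)$ be a subfleet of $S$, and call a slot \emph{old} if it is released at time at most $a$. Suppose that $\Delta_c^S(t)>\Delta_c^{S'}(t)$ for some $c\in\C$ and $t>a$. Let $M$ attain $F_c^S(t-1)$ and let $N$ attain $F_c^{S'}(t)$. Split $M$ into $M^-$, on the passengers up to $a$, and $M^+$, on $(a,t-1]$.

Then there are matchings $L_1,L_2\subseteq M^+\cup N$ of $(a,t-1]$, each using at most $|Z|-1$ old slots, such that:
\begin{enumerate}
\item Every old slot used by $L_1$ belongs to $Z$.
\item No old slot used by $L_2$ is used by $M^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:switch} to $M^+$ and $N$, obtaining $x$, $M'$ and $N'$. Suppose that $x$ is not old. Then $M^-$ does not use $x$, so $M^-\cup M'$ is a matching in $S$ of all its passengers up to $t$. Also, $N'$ is a matching of $(a,t-1]$ in $S'$. Hence
\[
F_c^S(t)+F_c^{S'}(t-1)\le c(M)+c(N)=F_c^S(t-1)+F_c^{S'}(t),
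\]
contrary to the assumption. So $x$ is old, and since $N$ uses it, $x\in Z$. Take $L_1=N'$. Its old slots lie in $Z\setminus\{x\}$.

The matchings $L_1$ and $M^+$ match the same passengers. Their symmetric difference therefore consists of disjoint alternating cycles and paths. Each path joins a slot used only by $L_1$ to a slot used only by $M^+$, and every slot used only by $L_1$ is an end of such a path.

Obtain $L_2$ from $L_1$ by switching to the edges of $M^+$ on every path whose $L_1$-end is old. Each switch gives up one old slot and takes at most one, so $L_2$ uses at most $|Z|-1$ old slots. After all the switches, every old slot of $L_2$ is used by $M^+$, and hence not by $M^-$.
\end{proof}

\subsection{Proof of Approximation}

Define
\[
\theta=2\gamma^2+\gamma-1=(2\gamma-1)(\gamma+1),\qquad \tau_0=0,\qquad \tau_m=\theta(\tau_{m-1}+1).
\]
Note that $\theta\ge2$, and that $\theta$ tends to $2$ as $\gamma$ tends to $1$.

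\begin{theorem}\label{thm:fleet}
Let $S$ be a fleet of any size, and let $S'=(a,Z)$ be a subfleet of size at most $m$. For every $b$ with $a\le b\le T$,
\[
\sum_{t\in(a,b]}\nabla^S(t)\le\tau_m\bigl(\pi^S(S')+F^{S'}(b)\bigr).
\]
\end{theorem}
\begin{proof}
We use induction on $m\ge1$. The argument below also covers $m=1$, where the inductive hypothesis is never invoked. Let $u=\pi^S(S')$. We may assume that $u$ is finite and that $b>a$.

Let $Y$ be a matching that attains $F^{S'}(b)$. For $a\le t\le b$, let $Y_t$ be the set of slots of $S'$ that are released by time $t$ and that $Y$ does not use for the passengers in $(a,t]$. Each passenger uses one slot and releases one, so $|Y_t|=|Z|\le m$.

We divide $(a,b]$ into blocks. Put $S_0=S$ and $a_1=a$. Given $a_i<b$, let $S_i=(a_i,Y_{a_i})$. Then $S_1=S'$, and each $S_i$ is a subfleet of $S_{i-1}$. Let $a_{i+1}$ be the \emph{last} $t\in(a_i,b]$ for which
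\begin{equation}\label{eq:exceed}
\Delta_c^{S_{i-1}}(t)>\Delta_c^{S_i}(t)\quad\text{for some }c\in\C.
\end{equation}
If there is no such $t$, let $a_{i+1}=a_i+1$. The construction ends with $a_{q+1}=b$ for some $q\ge1$. For $1\le i\le q$, let
\[
J_i=(a_i,a_{i+1}],\qquad f_i=F^{S_i}(a_{i+1}),
\]
and let $y_i$ be the length of $Y$ on the passengers in $J_i$. The part of $Y$ after $a_i$ is a matching in $S_i$. Therefore
\begin{equation}\label{eq:y}
f_i\le y_i\quad\text{for }i\ge1,\qquad F^{S_{i-1}}(a_{i+1})\le y_{i-1}+y_i\quad\text{for }i\ge2.
\end{equation}

If $t\in J_i$ and $1\le j<i$, then $t>a_{j+1}$, so $\Delta_c^{S_{j-1}}(t)\le\Delta_c^{S_j}(t)$ in every market. Chaining these inequalities gives
\begin{equation}\label{eq:dominate}
\nabla^S(t)\le\nabla^{S_{i-1}}(t)\qquad\text{for all }t\in J_i.
\end{equation}
Thus, on each block we may work with a fleet that remembers only the preceding block.

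Define
\begin{align*}
B_1&=2u+2\gamma f_1,\\
B_i&=\gamma^2(y_{i-1}+y_i)-f_{i-1}+\gamma f_i\qquad(i\ge2).
\end{align*}
These numbers are nonnegative by \eqref{eq:y}. We claim that
\begin{equation}\label{eq:block}
\sum_{t\in J_i}\nabla^{S_{i-1}}(t)\le(\tau_{m-1}+1)B_i.
\end{equation}
Write $e=a_{i+1}$ for the last passenger of the block. We show that $e$ contributes at most $B_i$, and that the other passengers together contribute at most $\tau_{m-1}B_i$.

If there are other passengers, then \eqref{eq:exceed} holds at $t=e$ for some market $c$. Apply Lemma~\ref{lem:drop} to $S_{i-1}$ and $S_i$, obtaining $M=M^-\cup M^+$, $N$, $L_1$ and $L_2$. Let $L=L_1$ if $i=1$, and $L=L_2$ otherwise. Let $\widehat Z$ be the set of old slots used by $L$. It is nonempty, because passenger $a_i+1$ can only use an old slot. So $\widehat S=(a_i,\widehat Z)$ is a subfleet of $S_{i-1}$ of size between $1$ and $m-1$. In particular, this situation cannot arise when $m=1$. Since $L$ is a matching in $\widehat S$, the inductive hypothesis gives
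\[
\sum_{t\in(a_i,e-1]}\nabla^{S_{i-1}}(t)\le\tau_{m-1}\bigl(\pi^{S_{i-1}}(\widehat S)+d(L)\bigr).
\]
To prove \eqref{eq:block}, it remains to bound by $B_i$ both $\nabla^{S_{i-1}}(e)$ and, when $|J_i|>1$, the quantity $\pi^{S_{i-1}}(\widehat S)+d(L)$.

\medskip\noindent\textbf{Case 1:} $i=1$.
A matching in $S$ of the passengers up to $a$ that avoids $Z$ can be joined with any matching in $S'$ of the later passengers. Hence, for every $c'\in\C$ and $a\le t\le e$,
\begin{equation}\label{eq:first}
F_{c'}^S(t)-F_{c'}^S(a)\le u+F_{c'}^{S'}(t)\le u+\gamma f_1.
\end{equation}
Taking $t=e$ and using $F_{c'}^S(e-1)\ge F_{c'}^S(a)$, we obtain $\nabla^S(e)\le B_1$.

Suppose that $|J_1|>1$. Since $c(M^-)\ge F_c^S(a)$, taking $t=e-1$ in \eqref{eq:first} gives $c(M^+)\le u+\gamma f_1$. Also $c(N)\le\gamma f_1$. Finally, $\widehat Z\subseteq Z$, so $\pi^S(\widehat S)\le u$. Therefore
\[
\pi^S(\widehat S)+d(L)\le u+c(M^+)+c(N)\le B_1.
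\]

\medskip\noindent\textbf{Case 2:} $i\ge2$.
By \eqref{eq:sandwich} and \eqref{eq:y}, every $c'\in\C$ satisfies
\begin{equation}\label{eq:later}
f_{i-1}\le F_{c'}^{S_{i-1}}(a_i)\le F_{c'}^{S_{i-1}}(e-1)\le F_{c'}^{S_{i-1}}(e)\le\gamma(y_{i-1}+y_i).
\end{equation}
It follows that $\nabla^{S_{i-1}}(e)\le\gamma(y_{i-1}+y_i)-f_{i-1}\le B_i$.

Suppose that $|J_i|>1$. The matching $M^-$ avoids $\widehat Z$, and it costs at most $\gamma\, d(M^-)$ in every market. By \eqref{eq:later}, the price of $\widehat S$ is thus at most $\gamma\, d(M^-)-f_{i-1}$. Moreover, $d(M)\le c(M)\le\gamma(y_{i-1}+y_i)$ and $d(N)\le c(N)\le\gamma f_i$. Therefore
\begin{align*}
\pi^{S_{i-1}}(\widehat S)+d(L)
&\le\gamma\, d(M^-)-f_{i-1}+d(M^+)+d(N)\\
&\le\gamma\, d(M)-f_{i-1}+d(N)\le B_i.
\end{align*}

This proves \eqref{eq:block}. We now add up the blocks. If $q\ge2$, then
\begin{align*}
\sum_{i=1}^qB_i={}&2u+\bigl(\gamma^2y_1+(2\gamma-1)f_1\bigr)\\
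&+\sum_{1<i<q}\bigl(2\gamma^2y_i+(\gamma-1)f_i\bigr)+\bigl(\gamma^2y_q+\gamma f_q\bigr).
\end{align*}
We have $f_i\le y_i$. Since $\gamma\ge1$, each of the numbers $2$, $\gamma^2+2\gamma-1$, $2\gamma^2+\gamma-1$ and $\gamma^2+\gamma$ is at most $\theta$. Hence
\[
\sum_{i=1}^qB_i\le\theta\Bigl(u+\sum_{i=1}^qy_i\Bigr)=\theta\bigl(u+F^{S'}(b)\bigr).
\]
The same bound holds for $q=1$, because $2\gamma\le\theta$. Combining it with \eqref{eq:dominate} and \eqref{eq:block} completes the induction.
\end{proof}

The second matching of Lemma~\ref{lem:drop} is what produces the base $2$. It contributes the term $-f_{i-1}$ to $B_i$, and this nearly cancels the term $\gamma f_{i-1}$ of the preceding block.

\begin{corollary}\label{cor:main}
With $\lambda=5k+1$, Pricing Scheme~\ref{scheme} satisfies
\[
\ALG\le28k\,2^k\cdot\OPT
\]
on every metric space and every sequence of passengers.
\end{corollary}
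\begin{proof}
Let $\C$ consist of the markets $c_v/(\lambda-1)$ for $v\in\{r_1,\ldots,r_T\}$. By \eqref{eq:range}, condition \eqref{eq:close} holds with $\gamma=(\lambda+1)/(\lambda-1)=1+\frac{2}{5k}$.

Let $S$ be the fleet that starts at time $0$ with the $k$ initial slots. It is a subfleet of itself with price $0$, and $F^S(T)=\OPT$. Corollary~\ref{cor:charge} with $v_t=r_t$, followed by Theorem~\ref{thm:fleet}, gives
\[
\ALG\le\sum_{t=1}^T\Delta_{r_t}(t)\le5k\sum_{t=1}^T\nabla^S(t)\le5k\,\tau_k\cdot\OPT.
\]
Now
\[
\theta=2\Bigl(1+\frac4{5k}\Bigr)\Bigl(1+\frac1{5k}\Bigr)\le2\exp(1/k).
\]
Since $\theta\ge2$, we have $\tau_k=\theta+\cdots+\theta^k\le2\theta^k\le2\exp(1)\,2^k$. The claim follows from $10\exp(1)<28$.
\end{proof}

\section{Pricing Taxis on Few Points}\label{sec:few}

When there are few locations, we can afford one market for each of them, and no induction is needed.

\subsection{One Market per Location}

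\begin{theorem}\label{thm:few}
Suppose that every slot is located in a set $V$ of $n$ points. With $\lambda=1$, Pricing Scheme~\ref{scheme} satisfies
\[
\ALG\le(2n-3)\OPT+2\sum_{t=1}^Td(r_t,V)\le(2n-1)\OPT.
\]
\end{theorem}
\begin{proof}
Let $v_t$ be a point of $V$ nearest to $r_t$, and let $O$ be a matching of length $\OPT$. Marginal costs are nonnegative, so
\[
\sum_{t}\Delta_{v_t}(t)\le\sum_{v\in V}\sum_t\Delta_v(t)=\sum_{v\in V}F_v(T)\le\sum_{(t,x)\in O}\ \sum_{v\in V}c_v(t,x).
\]
By \eqref{eq:range}, each term $c_v(t,x)$ is at most $2d(r_t,x)$. The term in which $v$ is the location of $x$ equals $0$. The last sum is therefore at most $2(n-1)\OPT$, and Corollary~\ref{cor:charge} gives the first inequality. The second holds because $O$ pays at least $d(r_t,V)$ for passenger $t$.
\end{proof}

Neither Section~\ref{sec:scheme} nor this proof uses the fact that passengers release slots. They apply to any collection of slots for which a matching of all passengers exists. Taking one slot for each unit of capacity, all released at time $0$, we obtain:

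\begin{corollary}\label{cor:transport}
Online transportation with $n$ sites and arbitrary capacities has a deterministic $(2n-1)$-competitive algorithm.
\end{corollary}

\subsection{A Matching Lower Bound}

We adapt the star construction for online matching \cite{KP93,KMV}, using the rides to make it repeatable.

\begin{theorem}\label{thm:lower}
For $n\ge3$ and $k\ge n-1$, there is an $n$-point metric on which no deterministic $k$-taxi algorithm has competitive ratio below $2n-3$.
\end{theorem}
\begin{proof}
Take a star with $n-1$ leaves and edges of length $1$. All taxis start at leaves, and all drop-offs will be at leaves. A lazy algorithm thus has all its taxis at leaves between rides. We describe a round in which the algorithm pays at least $2n-3$ and an offline schedule pays $1$. At the start and at the end of the round, the offline schedule has a taxi at every leaf.

Each leaf $v$ has a counter $Q(v)$, initially the number of offline taxis at $v$. A drop-off at $v$ increases the counter by one, and a pick-up at $v$ decreases it by one. The first passenger rides from the center to any leaf, which costs the algorithm $1$. From now on the counters sum to $k+1$, and at this moment they are all positive.

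While at least two counters are positive, proceed as follows. The algorithm has only $k$ taxis, so at some leaf $v$ it has fewer than $Q(v)$. Choose another leaf $w$ with a positive counter, and send $Q(v)$ passengers from $v$ to $w$. The algorithm must fetch a taxi from another leaf at least once, so it pays at least $2$. Afterwards $Q(v)=0$, and the number of positive counters has dropped by one.

After $n-2$ repetitions, only one leaf $z$ has a positive counter, and the algorithm has paid at least $1+2(n-2)$. No passenger was picked up at $z$. The offline schedule serves the first passenger from $z$ and all the others at no cost, which brings its $k$ taxis to $z$. We end the round with one ride from $z$ to each other leaf. These rides cost the offline schedule nothing and, since $k\ge n-1$, leave it with a taxi at every leaf. Repeating the round overcomes any additive constant.
\end{proof}

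If all pick-up points lie in $V$, the sum in Theorem~\ref{thm:few} vanishes. For $n=2$ the resulting ratio is $1$, which is trivially optimal. We conclude:

\begin{corollary}\label{cor:n}
For $n\ge2$ and every $k$, Pricing Scheme~\ref{scheme} with $\lambda=1$ is $(2n-3)$-competitive on every $n$-point metric. For $k\ge n-1$, no smaller deterministic ratio holds for all $n$-point metrics.
\end{corollary}

\section{Discussion}

\subsubsection*{The Remaining Factor of $k$}

The factor $k$ in Corollary~\ref{cor:main} comes from $\lambda$. Each level of the induction loses a factor $2+O(1/\lambda)$, so the analysis needs $\lambda$ of order $k$. For layered graph traversal the corresponding factor has been removed \cite{CT}. We do not know whether the $k$-taxi ratio is $\Theta(2^k)$.

\subsubsection*{Smaller Offline Fleets}

Theorem~\ref{thm:fleet} depends only on the size of the subfleet. Suppose that the offline schedule may use only $h$ of the $k$ initial taxis. These form a subfleet of price $0$, so the proof of Corollary~\ref{cor:main} with $\lambda=5h+1$ gives the ratio $28h\,2^h$, however large $k$ is.

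\subsubsection*{Strategic Passengers}

Our prices depend on the pick-up point, and we assume that the dispatcher observes it. The server prices of \cite{CEFJ} are more restricted: each server has one price, wherever the request appears. We make no claim about that model.

\subsubsection*{Oblivious Adversaries}

The lower bound $2^k-1$ does not apply to randomized algorithms against oblivious adversaries. There, the best lower bound we know is $\Omega(\log^2k)$, inherited from the $k$-server problem \cite{BCR}. It would be interesting to know whether a ratio polynomial in $k$ is achievable on all metrics.

\appendix
\section{Appendix}
\subsection{An Illustration of the Pricing Scheme}\label{app}

Two taxis start at the points $0$ and $4$ of the real line, and $\lambda=2$. Passengers appear at $1,0,1,0,1$, and each is dropped off where she was picked up. The table shows distance plus price for each taxi, with the chosen one in bold.

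\begin{center}
\begin{tabular}{ccccc}
\hline
$t$ & $r_t$ & Near taxi & Far taxi & $\Delta_{r_t}(t)$\\
\hline
1 & 1 & $\mathbf{1+2}$ & $3+6$ & 3\\
2 & 0 & $\mathbf{1+2}$ & $4+4$ & 3\\
3 & 1 & $\mathbf{1+2}$ & $3+2$ & 3\\
4 & 0 & $\mathbf{1+2}$ & $4+0$ & 3\\
5 & 1 & $1+2$ & $\mathbf{3-2}$ & 1\\
\hline
\end{tabular}
\end{center}

The price of the far taxi falls while the near one shuttles, until the fifth passenger takes it. Lemma~\ref{lem:charge} is tight in every row for $v=r_t$. Here $\ALG=7$ and $\OPT=3$, and the last column sums to $13=\ALG+\lambda\cdot\OPT$.

\end{document}
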